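\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Very free rational curves on Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth Fano variety in positive characteristic is separably rationally connected as soon as its tangent bundle is ample on one curve, of any genus. This answers a question of Gounelas for all Fano varieties and for all varieties of Picard number one.

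It follows that every smooth Fano variety with semistable tangent bundle is separably rationally connected, and that a smooth projective variety of Picard number one is separably rationally connected if and only if no positive tensor power of its cotangent bundle has a nonzero section.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety is separably rationally connected exactly when its tangent bundle is ample on some rational curve. In \cite{Gou}, Gounelas raised the problem of whether the genus matters.

\begin{ques}\label{question}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$. Suppose that $f^*T_X$ is ample for some morphism $f:C\to X$ from a smooth projective curve. Is $X$ separably rationally connected?
\end{ques}

In characteristic $0$ the answer is yes, by the theorem of Bogomolov and McQuillan \cite{BM,KST}. In characteristic $p$, Gounelas settled the case of surfaces.

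The question is of particular interest for Fano varieties. Koll\'ar asked whether all smooth Fano varieties are separably rationally connected \cite[IV.1.10.1]{Kol}, but Waldron and Witaszek have found a smooth Fano fourfold with no free rational curve \cite{WW}. So one needs a criterion. The following cases are known.

\begin{thm}\label{known}
A smooth Fano variety $X$ in characteristic $p$ is separably rationally connected in each of these situations.
\begin{itemize}
\item $X$ is a general complete intersection \cite{Zhu,CZ,Tian}.
\item $X$ is a complete intersection of index at least $2$, and $p$ is larger than the degrees of its equations \cite{STZ}.
\item $X$ has Picard number one, $T_X$ is semistable, and $X$ contains a free rational curve \cite{Tian}.
\end{itemize}
\end{thm}

Our main theorem answers Question \ref{question} for Fano varieties, in every dimension and characteristic.

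\begin{thm}\label{main}
Let $X$ be a smooth Fano variety over an algebraically closed field of characteristic $p>0$. Then $X$ is separably rationally connected if and only if $f^*T_X$ is ample for some morphism $f:C\to X$ from a smooth projective curve.
\end{thm}

Curves of large genus with this property come from restriction theorems. So we can remove from the last item of Theorem \ref{known} both the free rational curve and the condition on the Picard number.

\begin{cor}\label{stable}
Let $X$ be a smooth Fano variety in characteristic $p$. If $\mu_{\max}(\Omega_X)<0$ for some polarization, in particular if $T_X$ is slope semistable, then $X$ is separably rationally connected.
\end{cor}

We also get the analogue in characteristic $p$ of Mumford's conjecture \cite[IV.3.8.1]{Kol} for Picard number one.

\begin{cor}\label{mumford}
For a smooth projective variety $X$ of Picard number one in characteristic $p$, the following are equivalent.
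\begin{enumerate}
\item $X$ is separably rationally connected.
\item $T_X$ is ample on some curve.
\item $H^0(X,\Omega_X^{\otimes m})=0$ for all $m>0$.
\end{enumerate}
If $\operatorname{Pic}X$ is generated by an effective ample divisor, they are also equivalent to $H^0(X,\Omega^i_X)=0$ for all $i>0$.
\end{cor}

We do not settle Question \ref{question} for varieties of higher Picard number which are not Fano; see Remark \ref{nonfano}.

The proof follows the pattern of comb smoothing \cite{KMM}, \cite[II.7]{Kol}, where each tooth modifies the tangent bundle on the handle (compare \cite{GHS}). Since no free rational curve is available, we take a tooth to be a local degeneration of maps whose limit is a generic arc. The rational curves which bubble off may be obstructed, and we never deform them. Section \ref{sec:teeth} sets up this notion. In Section \ref{sec:jets} we produce the handle, a rational curve with a general jet, by refining the weighted jet construction of Guo and Xie \cite{GX}. Section \ref{sec:reduce} reduces the theorem to finding one tooth whose modification is positive in all directions.

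Teeth are constructed in Section \ref{sec:exist}. As in Tian and Zong \cite[Sections 5 and 6]{TZ}, we degenerate the source of an unobstructed map of higher genus, and we allow maps to acquire base points. Here the degeneration takes place at one point of a much more positive curve, so that all nearby maps are unobstructed and dimensions can be counted. In Section \ref{sec:proof} we combine teeth to make the modification as balanced as possible. If it is still not positive, it determines a subsheaf of $T_X$ over a jet scheme, whose degree contradicts the hypothesis. The corollaries are proved in Section \ref{sec:cor}.

\section{Preliminaries}

Throughout, $k$ is algebraically closed of characteristic $p$, all rings are $k$-algebras, and $q$ denotes a power of $p$. We write $F_q$ for the $q$-th power Frobenius. Let $X\subset\PP^N$ be a smooth connected projective variety of dimension $n\geq1$, with hyperplane class $H$ and tangent bundle $T$. Fix $c_0\geq 1$ such that $T(c_0H)$ and $\Omega_X(c_0H)$ are globally generated.

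\subsection{Very free curves of higher genus}
A \emph{curve} is a morphism $f:C\to X$ from a smooth connected projective curve, of genus $g_C$, over an algebraically closed extension of $k$. Put
\[
\mu(f)=\inf \frac{\deg Q}{\deg\nu},
\]
where $\nu:C'\to C$ runs over finite covers and $Q$ over quotient line bundles of $\nu^*f^*T$. The following facts are standard; see \cite{Bar}. The bundle $f^*T$ is ample if and only if $\mu(f)>0$. For $m\in\QQ$ the condition $\mu(f)>m$ is open in families. Every quotient bundle of $f^*T$ has slope at least $\mu(f)$, and $\mu(f)\geq -c_0H\cdot[f]$. Composing $f$ with a linear Frobenius of degree $q$ multiplies $[f]$ and $\mu(f)$ by $q$ and preserves the genus.

We call $f$ \emph{very free} if $\mu(f)>2g_C$. So $X$ has a very free curve over $k$ as soon as $T$ is ample on some curve. By Serre duality, $\Hom(C,X)$ is smooth of dimension $-K_X\cdot[f]+n(1-g_C)$ at a very free $f$, and restriction to an effective divisor of degree at most $\mu(f)-2g_C+1$ is a smooth morphism there. Moreover, $f^*T$ is an iterated extension of line bundles of positive degree. Indeed, by Riemann--Roch, a bundle of slope greater than $g_C$ has a line subbundle of positive degree.

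\begin{lem}\label{special}
Suppose that a curve $f$ specializes to a morphism from a projective curve whose components have multiplicities $m_i$ and normalizations $f_i:C_i\to X$. Then $\mu(f)\geq\sum m_i\mu(f_i)$.
\end{lem}

\begin{proof}
A pair $(\nu,Q)$ gives an effective $1$-cycle on $\PP(f^*T)$ of tautological degree $\deg Q$. Its specialization has degree $m_i\deg\nu$ over the $i$-th component, and its vertical part has nonnegative tautological degree.
\end{proof}

\begin{lem}\label{span}
If $X$ has a very free curve, then the classes of very free curves span $N_1(X)_\QQ$.
\end{lem}

\begin{proof}
Let $f:C\to X$ be very free and let $Z\subset X$ be a general complete intersection of very ample divisors of dimension one. The classes of such $Z$ span $N_1(X)_\QQ$. Evaluation at a point of $C$ is dominant. So there are a curve $Z'$ and a rational map $C\times Z'\dashrightarrow X$ which is very free on a general copy of $C$ and sends some copy of $Z'$ onto $Z$. Resolve it by a smooth surface $S$. Let $A$ be very ample on $S$ and let $C_1,\dots,C_l$ be general copies of $C$. For $l\gg0$, Lemma \ref{special} shows that $T$ is ample on a general member of $|A+C_1+\dots+C_l|$. These classes span $N_1(S)_\QQ$, whose image contains $[Z]$.
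\end{proof}

\subsection{Jets and differential lines}
Let $J_rX$ be the scheme of morphisms $\Spec k[t]/t^{r+1}\to X$. It is a Zariski locally trivial bundle of affine spaces over $X$, of dimension $n(r+1)$. Put $\FF=\bigcup_r k(J_rX)$. An arc $\gamma:\Spec\kappa[[t]]\to X$ over a field $\kappa$ is \emph{$r$-generic} if its $r$-jet lies over the generic point of $J_rX$, and \emph{generic} if this holds for all $r$. A generic arc is the same as an embedding $\FF\to\kappa$. Hence any two generic arcs become equal over a suitable common extension field. For a map $g$ in the variable $t$, Taylor expansion defines a map $j^rg$ to $J_rX$.

\begin{defn}
Let $0<\rho<n$. A \emph{differential line} in $\wedge^\rho T$ consists of integers $q,r$, a line bundle $L$ on $X$, and a homomorphism $\Phi:L\to F_q^*\wedge^\rho T$ between the pull-backs to $J_rX$ whose zero locus has codimension at least $2$. For $\beta\in N_1(X)$ we put $\deg_\Phi\beta=(L\cdot\beta)/q$.
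\end{defn}

Every line in $\wedge^\rho T\otimes\FF^{1/q}$ gives a differential line. Indeed, its Frobenius pull-back is defined over some $k(J_rX)$, its saturation on $J_rX$ is invertible, and $\operatorname{Pic}J_rX=\operatorname{Pic}X$.

\begin{lem}\label{degree}
If $f$ is very free, then $\deg_\Phi[f]\leq -K_X\cdot[f]-1$ for every differential line $\Phi$.
\end{lem}

\begin{proof}
The constant jets form a copy of $X$ in $J_rX$ with conormal bundle $\Omega_X^{\oplus r}$. The leading term of $\Phi$ along it is a nonzero map $L\to F_q^*\wedge^\rho T\otimes S^m(\Omega_X^{\oplus r})$ for some $m\geq0$. It stays nonzero on a general deformation of $f$. There $T$ is an iterated extension of line bundles of positive degree, so the target is an iterated extension of line bundles of degree at most $q(-K_X\cdot[f]-1)$.
\end{proof}

\subsection{Coordinates}
Let $\hat X\subset\mathbb A^{N+1}$ be the affine cone. Choose coordinates so that $x=(x_0,\dots,x_n):\hat X\to\mathbb A^{n+1}$ is finite and separable, and put $z_i=x_i/x_0$ for $1\le i\le n$. Fix finitely many line bundles which span $N^1(X)_\QQ$. Part (1) of the next lemma is a form of the Hensel--Tougeron lemma.

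\begin{lem}\label{hensel}
There is a nonzero form $\Delta\in k[x_0,\dots,x_n]$, divisible by $x_0$, with the following properties. On $U=\{\Delta\neq0\}\subset X$ the $z_i$ are \'etale coordinates, so that $T|_U=\OO_U^n$, and:
\begin{enumerate}
\item Let $A$ be a domain, complete with respect to an ideal $\mathfrak m$. Let $y\in A^{N+1}$ satisfy $0\neq\Delta(y)\in\mathfrak m$ and $y\in\hat X(A/\Delta(y)^5)$. Then there is a unique $y'\in\hat X(A)$ with $x(y')=x(y)$ and $y'\equiv y \bmod\Delta(y)^4$.
\item There is a matrix $M$ over $k[\hat X]$, whose column span contains $\Delta^2k[\hat X]^n$, such that the columns of $\Delta^{-1}M$ generate the pull-back of $T$ to $\hat X\setminus0$. The fixed line bundles are trivial on $U$ and have similar descriptions.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be a linear form generating $k(\hat X)$ over $k(x)$, with minimal polynomial $G(x,w)$ and discriminant $\delta(x)$. In $k[\hat X]$ the derivative $G_w$ divides $\delta$, and $\delta x_i=P_i(x,w)$ for polynomials $P_i$. Suppose that $\delta^2$ divides $\Delta$. In (1), Newton's method gives a unique root $w'$ of $G(x(y),\cdot)$ close to $w(y)$, and $w'\equiv w(y)$ modulo $\Delta^5/\delta$. Then $y_i'=P_i(x(y),w')/\delta$ is the required point. Now enlarge $\Delta$ so that the $z_i$ are \'etale and the line bundles are trivial on $U$. Every vector bundle on $\hat X\setminus 0$ is generated by finitely many sections, so (2) holds after replacing $\Delta$ by a power.
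\end{proof}

\section{Teeth and their lattices}\label{sec:teeth}

Let $O=\kappa[[\pi]]$ with $\kappa$ algebraically closed, let $K$ be its fraction field, and let $\Sigma$ be the punctured spectrum of $O[[t]]$. All vector bundles on $\Sigma$ are free. So a morphism $g:\Sigma\to X$ is given by a point $\hat g\in\hat X(O[[t]])$ with no zero on $\Sigma$. The restriction of $g$ to $\pi=0$ extends to an arc $\gamma$ over $\kappa$, the \emph{reduction} of $g$. We call $g$ a \emph{germ} if $\gamma(0)\in U$.

Resolve $g$ by blowing up points. The exceptional part of the divisor $\pi=0$ pushes forward to an effective class $[g]\in N_1(X)$. For a vector bundle $W$ on $X$, the reduction of $\Gamma(\Sigma,g^*W)$ modulo $\pi$ is a lattice in $\gamma^*W[1/t]$, and this construction commutes with tensor operations. For a line bundle $L$ the lattice is $t^{-L\cdot[g]}\gamma^*L$, because exceptional curves have degree zero on the divisor $\pi=0$. For $W=T$ we denote it by $\Lambda(g)\subset\kappa((t))^n$. In a suitable basis $e_1,\dots,e_n$ of $\kappa[[t]]^n$,
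\begin{equation}\label{type}
\Lambda(g)=\bigoplus\kappa[[t]]\,t^{-a_i}e_i,\qquad a_1\geq\dots\geq a_n.
\end{equation}
We call $a(g)=(a_1,\dots,a_n)$ the \emph{type}, and put
\[
w_i(g)=a_1+\dots+a_i,\qquad |g|=w_n(g)=-K_X\cdot[g].
\]
The global sections of $T(c_0H)$ and $\Omega_X(c_0H)$ show that $|a_i|\leq c_0H\cdot[g]$.

\begin{defn}
A \emph{tooth} is a germ $g$ with $[g]\ne0$ whose reduction is generic. It is \emph{positive} if $a_n\geq1$. A germ \emph{avoids} a closed subset $Z\subset J_rX$ if $j^rg(\Sigma)$ does not meet $Z$. A tooth is \emph{pointed} if its expansion at $t=0$ is a generic arc over $K$.
\end{defn}

\subsection{Truncated germs}
A lattice depends on finitely many coefficients only. To use this, we allow an arbitrary valuation ring $V$, with fraction field $K$ and residue field $\kappa$. A monic polynomial in $V[t]$ is \emph{distinguished} if it reduces to a power of $t$. A vector over $K(t)$ is \emph{integral} if some distinguished polynomial multiplies its entries into $V[t]$. For a $K[t]$-module $\cN\subset K(t)^n$, let $\overline{\cN}\subset\kappa((t))^n$ be the $\kappa[[t]]$-span of the reductions of its integral elements.

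A \emph{truncated germ} over $V$ is a pair $(y,D)$, with $y\in V[t]^{N+1}$ and $D$ distinguished of degree $e>0$, such that:
\begin{enumerate}
\item[(a)] $y\in\hat X(V[t]/D^5)$, and $\Delta(y)$ is $D$ times a unit of this ring;
\item[(b)] the entries of $y$ generate the unit ideal of $K[t]/D$.
\end{enumerate}
It is \emph{general} if the reduction of $y$ is congruent modulo $t^{5e}$ to $t^d\hat\gamma$, where $\hat\gamma$ is a primitive coordinate vector of a $5e$-generic arc over an extension of $\kappa$. Then $e=d\deg\Delta$.

Let $\cN(y)$ be the $K[t]$-module generated by $DK[t]^n$ and the columns of $D^{-1}M(y)$. It is a $K$-point of a Grassmannian of the free $V$-module $D^{-1}V[t]^n/DV[t]^n$, and $\overline{\cN(y)}$ is the specialization of that point.

A germ $g$ with $[g]\neq0$ gives a truncated germ: $D$ is the Weierstrass polynomial of $\Delta(\hat g)$, and $y\equiv\hat g\bmod D^5$. We write $\cN(g)=\cN(y)$. If $[g]=0$ we put $D=1$ and $\cN(g)=K[t]^n$. By Lemma \ref{hensel}(2), $\cN(g)$ generates the sections of $g^*T$ over $O[[t]][1/\pi]$. Hence $\Lambda(g)=\overline{\cN(g)}$. The same applies to the fixed line bundles. Thus $\Lambda(g)$ and $[g]$ depend only on $D$ and on $\hat g$ modulo $D^2$.

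\begin{lem}\label{realize}
\leavevmode
\begin{enumerate}
\item Let $(y,D)$ be a general truncated germ over a valuation ring. Then some tooth has the same type as $\overline{\cN(y)}$.
\item Let $h$ be a germ which avoids $Z$ and whose truncated germ is general. Then some pointed tooth of class $[h]$ avoids $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a finitely generated subalgebra of $V$ over which $(y,D)$, condition (a) and the point of the Grassmannian are defined. Its localization at the center of $V$ is not a field, since $y$ reduces to a multiple of $t$. So it is dominated by a discrete valuation ring. After completing and extending the residue field, we may assume that $V=\kappa[[\pi]]$.

Let $u_i=\sum_ju_{ij}t^j$ for $0\le i\le n$, where the $u_{ij}$ are indeterminates. Add $D^5u_i$ to $y_i$, and apply Lemma \ref{hensel}(1) over $\kappa[u_{ij}][[\pi,t]]$. We get a germ $g_u$ over $\kappa'[[\pi]]$, where $\kappa'$ is the algebraic closure of $\kappa(u_{ij})$. It has the required type, as $\hat g_u\equiv y\bmod D^4$. On its reduction, the Taylor coefficients of the $z_i$ of order less than $5e-d$ lie in $\kappa$ and are algebraically independent over $k$. The others are algebraically independent over $\kappa$. So the reduction is generic.

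(2) Make the same construction with $\hat h$ in place of $y$. Then $g_u$ specializes to $h$ at $u=0$. Lift $Z$ to the jets of $\hat X\setminus 0$, take its closure among the jets of $\mathbb A^{N+1}$, and pull back its ideal by $j^r\hat g_u$. We get an ideal $I_u$, which has finite colength exactly when $g_u$ avoids $Z$. By semicontinuity the colength of $I_u+(\pi,t)^c$ is at most that of $I_0$, for every $c$. So $g_u$ avoids $Z$.

Choose $\tau\in\pi\kappa[[\pi]]$ with $D(\tau)\neq0$. The Taylor coefficients of the $u_i$ at $\tau$ reduce to the $u_{ij}$, so they are algebraically independent over $\kappa((\pi))$. The same then holds for those of $x(\hat g_u)$. Thus $g_u(\tau+t)$ is a pointed tooth.
\end{proof}

\subsection{Attaching teeth to a germ}

\begin{lem}\label{attach}
Let $h$ be a germ over $O$ with generic reduction, possibly of class zero. Let $V$ be a valuation ring dominating $O$, with algebraically closed fraction field $K'$. Let $\tau_1,\dots,\tau_l\in\pi O$ be distinct, with $l\geq1$, and let $g_j$ be a tooth over $K'[[\pi']]$ whose reduction is the arc $h(\tau_j+t)$. Define $\cN\subset K'(t)^n$ by replacing the completion of $\cN(h)\otimes K'$ at each $\tau_j$ by $\Lambda(g_j)$. Then there is a tooth $g$ of the same type as $\overline\cN$. It satisfies
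\[
|g|=|h|+\sum|g_j|,\qquad w_i(g)\leq w_i(h)+\sum w_i(g_j).
\]
\end{lem}

\begin{proof}
Regard $\hat g_j$ as a series in $t-\tau_j$. Let $D_0,D_1,\dots,D_l$ be the Weierstrass polynomials attached to $h,g_1,\dots,g_l$, and let $D$ be their product. They are pairwise comaximal in $K'[[\pi']][t]$, since $h(\tau_j)\in U$. Put $P=\prod(t-\tau_j)^{H\cdot[g_j]}$, and scale $\hat g_j$ by a unit so that it reduces to $P\hat h$ modulo $\pi'$. Let $y$ be the polynomial vector of degree less than $5\deg D$ with
\[
y\equiv P\hat h \bmod D_0^5,\qquad y\equiv\hat g_j\bmod D_j^5.
\]
Modulo $\pi'$, it is the Weierstrass remainder of $P\hat h$, which has coefficients in $O$. So $y$ and $D$ have coefficients in the valuation ring $V+\pi'K'[[\pi']]$. As $\Delta$ is homogeneous, they form a truncated germ over it, which is general because $h$ has generic reduction. The module $\cN(y)$ specializes to $\cN$ modulo $\pi'$, and then to $\overline\cN$. Lemma \ref{realize}(1) gives $g$.

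Specialization in a Grassmannian preserves dimension, which gives the formula for $|g|$. The lattice $\wedge^i\overline\cN$ is spanned by reductions of integral elements of $\wedge^i\cN$. Such an element has the form
\begin{equation}\label{element}
\prod_j(t-\tau_j)^{-w_i(g_j)}\cdot v,\qquad v\in\Gamma(\Sigma,h^*\wedge^iT)\otimes_OV.
\end{equation}
Indeed, $v$ lies in this module after tensoring with $K'$. It also lies in it after multiplication by a distinguished polynomial. Division by a distinguished polynomial introduces no denominators, so $v$ lies in the module. This gives the bound on $w_i(g)$.
\end{proof}

We shall use the following special case. Let $g,g'$ be teeth. Embed their residue fields, in any way over $\FF$, into one algebraically closed field $\kappa$. They then have the same reduction $\gamma$. Let $O=\kappa[[\tau]]$, and let $V$ be the valuation ring of the algebraic closure of $\kappa((\tau))$. The arc $\gamma(\tau+t)$ gives an embedding $\FF\to O$ lifting $\FF\subset\kappa$. It extends to a section $\sigma:\kappa\to V$ of the residue map: first lift a transcendence basis, then take the algebraic closure inside $V$. Apply Lemma \ref{attach} to the constant germ $h=\gamma$, with $g$ at $t=0$ and $\sigma(g')$ at $t=\tau$. We denote the resulting tooth by $g\#g'$. Then
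\begin{equation}\label{sum}
|g\#g'|=|g|+|g'|,\qquad w_i(g\#g')\leq w_i(g)+w_i(g').
\end{equation}

\section{Rational curves with general jets}\label{sec:jets}

\begin{prop}\label{dense}
If $X$ has a very free curve, then for every $r$ the $r$-jets of morphisms $\PP^1\to X$ are Zariski dense in $J_rX$.
\end{prop}

The weighted jet space below, its intersection number, and the passage from jets to polynomial maps are those of Guo and Xie \cite{GX}; the harmonic sum goes back to Demailly \cite{Dem}. We cut this space as in the proof of Zhang's inequality on successive minima \cite{Zha}.

\begin{proof}
Suppose not. Then there is a nonconstant polynomial $\Theta$ in the $z_i$ and their Hasse derivatives of order at most $r$ which vanishes identically along every map $\PP^1\to X$ meeting $U$, over any extension of $k$.

We claim that the $j$-jets of such maps, centered in $U$, lie in a subvariety of dimension at most
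\begin{equation}\label{small}
(n-\delta)j+O(1)
\end{equation}
for some $\delta>0$. The truncations of $z(t)$ satisfy $\Theta(z)\equiv0\bmod t^{j-r+1}$. Let $\Theta_0$ be the top homogeneous part of $\Theta$, of degree $e$. Choose a polynomial vector $\zeta(t)$ with $\Theta_0(\zeta)(0)\neq0$, and choose $q>r$. For every polynomial $u$ we have
\[
\Theta_0(u(t^q)\zeta)=u(t^q)^e\,\Theta_0(\zeta).
\]
So $\Theta_0$ is nonzero modulo $t^{j-r+1}$ at all nonzero points of a linear space of dimension $j/(qe)-O(1)$. Intersecting in the hyperplane at infinity gives the claim.

Let $f:C\to X$ be a very free curve meeting $U$, and put $d=H\cdot[f]$. Twist $\hat X\times C$ by the line bundle $f^*\OO(1)$, so that $f$ lifts to a section away from the vertex. Consider the $m$-jets in the fibers which are based on this section. Remove the constant jets and divide by scaling of $t$. We get a bundle of weighted projective spaces $Y\to C$, of total dimension $(n+1)m$. Let $\xi$ be its tautological $\QQ$-divisor, which is relatively ample, and let $Y_c$ be a fiber. For a subvariety $Z$ dominating $C$, put
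\[
\hgt(Z)=\frac{\xi^{\dim Z}\cdot Z}{\xi^{\dim Z-1}\cdot Y_c\cdot Z},\qquad \hgt(\emptyset)=0.
\]
Suppose that a function of weight $j$, with values in a line bundle of degree $\ell$ on $C$, is nonzero on $Z$. Its divisor has class $j\xi+\ell Y_c$, and vertical components have positive $\xi$-degree. So some horizontal component $Z'$ satisfies
\begin{equation}\label{cut}
\hgt(Z')\leq\hgt(Z)+\ell/j.
\end{equation}
If $Z$ is a curve, this holds with $Z'=\emptyset$.

Filter $f^*T$ with line bundle quotients of degrees $\ell_1,\dots,\ell_n\geq1$, listed starting from a quotient of $f^*T$. Locally on $C$, choose \'etale coordinates $y_1,\dots,y_n$ on $X$ centered at $f$ and adapted to the filtration. Add a centered coordinate $y_{n+1}$ along the rulings of the cone, with $\ell_{n+1}=0$. Order their Taylor coefficients $y_{i,j}$, $1\le j\le m$, first by $j$ and then by $i$. On the locus where its predecessors vanish, $y_{i,j}$ is a globally defined function of weight $j$ with values in a line bundle of degree $\ell_i$. These loci are weighted projective subbundles, for which \eqref{cut} is an equality. Hence
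\[
\hgt(Y)=-\sum_{i,j}\ell_i/j=(K_X\cdot[f])\log m+O(1).
\]
Here and below $O(1)$ is independent of $m$.

Let $b$ bound the degrees of equations of $\hat X$. The Taylor coefficients of order $j$ of the ambient coordinates $x_0,\dots,x_N$ are functions of weight $j$ with values in $f^*\OO(1)$. Starting from $Y$, cut by those with $j>m/b$, as long as one of them is nonzero. There are at most $(n+1)m$ cuts, and each raises the height by at most $bd/m$. We reach $Z$ with
\begin{equation}\label{upper}
\hgt(Z)\leq \hgt(Y)+O(1).
\end{equation}
For large $m$ this is negative, so $Z\neq\emptyset$. A point of $Z$ is a polynomial vector of degree at most $m/b$ which satisfies the equations of $\hat X$ modulo $t^{m+1}$. So it satisfies them exactly, and it defines a map $\PP^1\to X$.

Now cut $Z$ down to the empty set, using at each step the first $y_{i,j}$ which is nonzero. The coordinates used are algebraically independent on the cone over the generic fiber of $Z$. Indeed, a relation not divisible by the first of them would restrict to a relation among the others on the next subvariety. By \eqref{small}, at least $\delta j-O(1)$ of the coordinates with $i\leq n$ and weight at most $j$ are not used. So \eqref{cut} and partial summation give
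\[
\hgt(Z)\geq-\sum_{\text{used}}\ell_i/j\geq\hgt(Y)+\delta\log m-O(1).
\]
For large $m$ this contradicts \eqref{upper}.
\end{proof}

\section{Reducing the main theorem to a positive tooth}\label{sec:reduce}

The dimension count in the next proof is the one used for combs in \cite[II.7.9]{Kol}: with many teeth, all but a bounded number can be smoothed.

\begin{prop}\label{reduce}
If $X$ has a very free curve and a positive tooth, then $X$ is separably rationally connected.
\end{prop}

\begin{proof}
Let $(y,D)$ be the truncated germ of the tooth, over $O=\kappa[[\pi]]$, with $d,e$ as above. Put $r=5e-d$ and $J=J_{r-1}X$. Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis. By positivity there are $v_i\in O[t]^n$ which reduce to $t^{e-1}\epsilon_i$ and satisfy $D^{-1}v_i\in\cN(y)$.

Choose a finitely generated subalgebra $B\subset O$, containing $\pi$ and the coefficients of $y,D,v_i$, such that:
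\begin{itemize}
\item condition (a) holds over $B$;
\item condition (b) and the relations $D^{-1}v_i\in\cN(y)$ hold over $B[1/\pi]$;
\item modulo $\pi B$ we have $D=t^e$, $v_i=t^{e-1}\epsilon_i$ and $y=t^d\bar y$, where $\bar y(0)\in\hat X(B/\pi)$ and $\Delta(\bar y(0))$ is a unit.
\end{itemize}
For the last item one adjoins finitely many quotients by $\pi$ and inverses of units. Put $B_0=\Spec B/\pi$. The point $\bar y(0)$ and the series $\bar y_i/\bar y_0$, $1\le i\le n$, define a morphism $B_0\to J$. It is dominant because the tooth has generic reduction. So over a dense open set $J^\circ\subset J$ its fibers are nonempty of dimension $\dim B-1-nr$.

By Proposition \ref{dense}, there is $f:\PP^1\to X$ whose jet lies in $J^\circ$ at one point of $\mathbb A^1$, hence at all but finitely many. Choose $m$ such points $t_1,\dots,t_m$, and closed points $b_j\in B_0$ over the jets. Let $S$ be the completed local ring of $(\Spec B)^m$ at $(b_1,\dots,b_m)$. Write $\pi_j,y^{j},D_j$ for the data on the $j$-th factor.

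For a local Artin $S$-algebra $A$ with residue field $k$, consider the deformations $G$ over $A$ of the restriction of $f$ to $\PP^1\setminus\{t_1,\dots,t_m\}$ which satisfy
\begin{equation}\label{condition}
y^{j}_0(t)\,z_i(G(t_j+t))-y^{j}_i(t)\in D_j^5A[[t]]\qquad(1\leq i\leq n,\ 1\leq j\leq m).
\end{equation}
The left side is an element of $A((t))$, and the condition holds for $f$ over $k$. Along a small extension, $G$ lifts on the affine curve. Since $D_j^5/y^j_0$ reduces to $t^r$ times a unit, the failure of \eqref{condition} lies in $\bigoplus_jk((t))^n/t^rk[[t]]^n$. It can be changed by any section of $f^*T$ on the affine curve. So, with $E=r\sum t_j$, this functor has relative tangent space $H^0(f^*T(-E))$ and obstruction space $H^1(f^*T(-E))$. It commutes with fiber products of Artin algebras. It is therefore pro-represented by a complete local $S$-algebra $R$, and the usual count of generators and relations gives
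\[
\dim R\geq m\dim B+\chi(f^*T)-mnr.
\]
Modulo all the $\pi_j$, condition \eqref{condition} says that $G$ extends to $\PP^1$ with the prescribed jets. So $R/(\pi_1,\dots,\pi_m)$ is a completed local ring of $\Hom(\PP^1,X)\times_{J^m}B_0^m$, and
\[
\dim R/(\pi_1,\dots,\pi_m)\leq h^0(f^*T)+m(\dim B-1-nr).
\]
Hence at least $m-h^1(f^*T)$ of the $\pi_j$ are nonzero on a component of $\Spec R$ of maximal dimension. Choose a local homomorphism $R\to k[[s]]$ under which they stay nonzero. Let $I$ be the set of $j$ for which $\pi_j$ has nonzero image.

For each $j$, replace $y^j_i$ by $y^j_0z_i(G)$ for $1\le i\le n$, and apply Lemma \ref{hensel}(1). We get $\hat g_j\in\hat X(k[[s,t]])$ with $\hat g_j\equiv y^j\bmod D_j^4$. Modulo $s$, it defines an arc with the same center and the same coordinates $z_i$ as $f(t_j+t)$. As the $z_i$ are \'etale, it agrees with $G$ over $(k[s]/s^l)((t))$ for every $l$. By formal gluing, $G^*\OO(1)$ and its $N+1$ sections extend to $\PP^1$ over $k[s]/s^l$, with local form $\hat g_j$. By Grothendieck's existence theorem they algebraize. We obtain a rational map $G:\PP^1_{k[[s]]}\dashrightarrow X$ which restricts to $f$ on the special fiber.

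If $j\notin I$, then $\hat g_j$ is $t^d$ times a primitive vector, and $G$ is a morphism at $t_j$. If $j\in I$, then $\hat g_j$ is a germ by (b), and the $v_i$ show that its lattice contains $t^{-1}k[[t]]^n$. The reflexive extension of $G^*T$ is a vector bundle on $\PP^1_{k[[s]]}$. Its special fiber contains $f^*T(\sum_{j\in I}t_j)$, so it is ample if $m$ is large. Then its generic fiber is ample, and $G$ is a very free rational curve over $k((s))$.
\end{proof}

\section{Teeth on Fano varieties}\label{sec:exist}

In this section and the next, $X$ is Fano and has a very free curve.

\begin{prop}\label{exist}
Let $\alpha$ be the class of a very free curve. There is a finite set $\Xi\subset N_1(X)$ with the following property. For every $q$ and every closed $Z\subset J_rX$ of codimension at least $2$, there are pointed teeth $h_i$ avoiding $Z$ such that $q\alpha-\sum[h_i]\in\Xi$.
\end{prop}

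\begin{proof}
Let $\mathsf g$ be the genus of the given curve, and put $d=qH\cdot\alpha+2\mathsf g$. We may increase $r$ so that $r\geq5d\deg\Delta$. By Lemma \ref{realize}(2), it suffices to find germs $h_i$ which avoid $Z$, have $r$-generic reduction, and satisfy $H\cdot[h_i]\leq d$. Germs of class zero can be discarded.

We use the following observation. If a curve satisfies $\mu> 2g_C+r$, then the generic member of its component of $\Hom(C,X)$ avoids $Z$ at all points where a given coordinate $t$ is \'etale. This is because the jet map at each point is smooth and $Z$ has codimension at least $2$.

\emph{The degeneration.} By Frobenius, there is a very free $f:C\to X$ of genus $\mathsf g$ with
\[
\mu(f)>c_0d+2\mathsf g+d(r+1).
\]
Fix $o\in C$ and a coordinate at $o$. Replace $f$ by its generic deformation, over an algebraically closed field $k_1$, so that its arc at $o$ is $r$-generic. After enlarging $k_1$, there is a very free $f':C'\to X$ of genus $\mathsf g$ and class $q\alpha$ through $f(o)$. Attach $C'$ to $C$ at $o$, and choose a smoothing $\cC$ of $C\cup C'$ over $k_1[[s]]$. Since $H^1(C\cup C',T)=0$, the map extends to $G:\cC\to X$. The generic fiber $\cC_\eta$ has genus $2\mathsf g$, and $\mu(G_\eta)\geq\mu(f)$ by Lemma \ref{special}. Let $\mathcal H$ be a component of $\Hom(\cC_\eta,X)$ through $G_\eta$. Then
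\begin{equation}\label{lower}
\dim\mathcal H\geq-K_X\cdot([f]+q\alpha)+n(1-2\mathsf g).
\end{equation}

Let $\mathcal L$ be the line bundle on $\cC$ defined by $H\cdot[f]+d$ sections disjoint from $C'$. Let $\mathbf P$ be the projective space over $k_1[[s]]$ of $(N+1)$-tuples of sections of $\mathcal L$. As $\mathcal L$ is trivial on $C'$, its special fiber embeds in the space of tuples of sections of $\mathcal L|_C$. So a point of the special fiber is determined by a map from $C$ and an effective base divisor on $C$.

Consider pairs $(G',E)$, where $G'\in\mathcal H$ and $E$ is an effective divisor on $\cC_\eta$ with $G'^*\OO(1)(E)\cong\mathcal L$. The degree of $E$ is the genus $2\mathsf g$, so these pairs form a scheme which is proper and surjective over $\mathcal H$. Choose a component surjecting onto $\mathcal H$. It maps injectively to $\mathbf P_\eta$. Let $\mathcal Q\subset\mathbf P$ be the closure of its image.

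A point of $\mathcal Q$ over $G_\eta$ specializes to a point $P$ whose map is $f$. The base divisor of $P$ has degree $d$. Its part away from $o$ is a limit of part of $E$, so has degree at most $2\mathsf g$. Let $Q$ be a component through $P$ of the special fiber of $\mathcal Q$. Then $\dim Q\geq\dim\mathcal H$. Let $f_1:C\to X$ be the map at the geometric generic point of $Q$. Its base divisor has degree at most $d$.

\emph{The germ at $o$.} The graph of $f_1$ specializes to the graph of $f$ plus vertical curves. Their $H$-degree is at most $d$ in total, and at most $2\mathsf g$ away from $o$. By Lemma \ref{special},
\begin{equation}\label{free}
\mu(f_1)>2\mathsf g+d(r+1).
\end{equation}
The graph of the generic deformation of $f_1$ specializes to the same cycle, over some discrete valuation ring. Complete this family at $o$. We get a germ $h_0$ of the required kind such that
\begin{equation}\label{rest1}
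[f_1]-[f]-[h_0]\ \text{ is effective of $H$-degree at most }2\mathsf g.
\end{equation}

\emph{The other base points.} Specialize the generic point of $\mathcal Q$ to the generic point of $Q$, over a complete discrete valuation ring with algebraically closed residue field. Let $c_1,\dots,c_l$ be the points of the base divisor of the limit, other than $o$ and the at most $2\mathsf g$ limits of points of $E$. Choose a rational function $t$ on $\cC$ which is a relative \'etale coordinate at all the $c_i$. Call $c_i$ \emph{good} if the arc of $f_1$ at $c_i$ is $r$-generic. Completing the family at a good point gives a germ $h_i$ of the required kind. Its $H$-degree is the multiplicity of the base point, so $[h_i]\neq0$ and $-K_X\cdot[h_i]\geq1$.

By \eqref{free}, the jet map $\Hom(C,X)\times C^l\dashrightarrow(J_rX)^l$ is smooth at $(f_1,c_1,\dots,c_l)$. So each point which is not good lowers by at least one the transcendence degree of this tuple over $k_1$. The generic point of $Q$ is determined by $f_1$ and its base divisor. Therefore
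\[
\dim Q\leq-K_X\cdot[f_1]+n(1-\mathsf g)+2\mathsf g+\sum_{c_i\text{ good}}(-K_X\cdot[h_i]).
\]
The class $\beta=[f]+q\alpha-[f_1]-\sum_{c_i\text{ good}}[h_i]$ is effective, being part of the limit cycle. Comparing with \eqref{lower}, we get
\begin{equation}\label{rest2}
-K_X\cdot\beta\leq(n+2)\mathsf g.
\end{equation}
By \eqref{rest1} and \eqref{rest2}, the class $q\alpha-[h_0]-\sum_{c_i\text{ good}}[h_i]$ is effective, of degree bounded independently of $q$ and $Z$. There are finitely many such classes.
\end{proof}

\begin{cor}\label{supply}
There is $\eta\in(0,1]$ with the following property. For every closed $Z\subset J_rX$ of codimension at least $2$, there are pointed teeth $h_1,\dots,h_l$ avoiding $Z$, with $l\geq 1$, such that every differential line $\Phi$ satisfies
\[
\sum\deg_\Phi[h_j]\leq(1-\eta)\sum|h_j|.
\]
\end{cor}

\begin{proof}
By Lemma \ref{span}, choose a basis $\alpha_1,\alpha_2,\dots$ of $N_1(X)_\QQ$ consisting of very free classes. Apply Proposition \ref{exist} to each $\alpha_i$ with one large $q$, and collect all the teeth. Their total class $\beta$ lies in a finite set independent of $Z$, and all its coordinates in this basis are at least $1$. By Lemma \ref{degree}, $\deg_\Phi\beta\leq-K_X\cdot\beta-1$. Let $1/\eta$ be the maximum of $-K_X\cdot\beta$ on that finite set.
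\end{proof}

\begin{rem}\label{nonfano}
The essential use of the Fano hypothesis is in passing from \eqref{rest2} to a bound on $\beta$. Without it, a large class on which $K_X$ is nonnegative could be lost.
\end{rem}

\section{Proof of the main theorem}\label{sec:proof}

By Proposition \ref{reduce}, Theorem \ref{main} follows from the next result.

\begin{thm}\label{positive}
A smooth Fano variety with a very free curve has a positive tooth.
\end{thm}

The normalized types $a(g)/|g|$ of teeth are bounded. Let $\mathcal A\subset\mathbb R^n$ be the set of their limits along sequences with $|g|\to\infty$. It is compact, and it is nonempty by Corollary \ref{supply} and \eqref{sum}. For $b\in\mathcal A$ write $w_i(b)=b_1+\dots+b_i$, so that $w_i(b)>0$ and $w_n(b)=1$. Fix $m>n/\eta$, and choose $a\in\mathcal A$ minimizing
\[
\Psi(b)=\sum_i\exp(-mb_i).
\]
By strict convexity and Karamata's inequality,
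\begin{equation}\label{minimal}
\text{if $b\in\mathcal A$ and $w_i(b)\leq w_i(a)$ for all $i$, then $b=a$.}
\end{equation}
Let $\cT_\epsilon$ be the collection of teeth with $|g|\geq1/\epsilon$ and $w_i(g)\leq(w_i(a)+\epsilon)|g|$ for all $i$. It is closed under $\#$ by \eqref{sum}. By \eqref{minimal}, the normalized types of its members tend uniformly to $a$ as $\epsilon\to0$.

Call $\rho$ a \emph{break} if $a_\rho>a_{\rho+1}$. For two vectors $v,v'$, let $[v,v']$ denote the collection of their $2\times2$ minors. Let $v^{(q)}$ be obtained by raising the entries of $v$ to the $q$-th power.

We first show that at a break, the most positive directions of all nearly minimal teeth agree to high order. For free rational curves, the analogous canonical subsheaf was constructed by Shen \cite{Shen}.

\begin{lem}\label{align}
Let $\rho$ be a break. There are $\epsilon,\delta>0$ and a differential line $\Phi$ in $\wedge^\rho T$ with the following property. If $g\in\cT_\epsilon$ has reduction $\gamma$ and $v\in t^{w_\rho(g)}\wedge^\rho\Lambda(g)$, then
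\[
[v^{(q)},\Phi(j^r\gamma)]\equiv0\mod t^{\lfloor\delta|g|\rfloor}.
\]
\end{lem}

\begin{proof}
In the notation of \eqref{type}, the module $t^{w_\rho(g)}\wedge^\rho\Lambda(g)$ is generated by $e_1\wedge\dots\wedge e_\rho$ modulo $t^{a_\rho(g)-a_{\rho+1}(g)}$. Choose a generator $\lambda_g(t)$ modulo this power of $t$ which is a polynomial vector with one entry equal to $1$.

Put $\delta=(a_\rho-a_{\rho+1})/3$. Let $g,g'\in\cT_\epsilon$ with $|g|\leq|g'|\leq2|g|$, and put
\[
G=\lceil2\delta|g|\rceil,\qquad l=w_\rho(g)+w_\rho(g')-w_\rho(g\#g').
\]
All three teeth lie in $\cT_\epsilon$. So if $\epsilon$ is small, the gaps at $\rho$ in the types of $g$ and $g'$ are at least $G$, and $0\le l\leq\delta|g|$.

We use the notation of the construction of $g\#g'$. By \eqref{element}, there is a vector $v$ over $V[t]$ whose reduction has order $l$ at $t=0$, such that
\[
v\equiv u\lambda_g(t)\bmod t^G,\qquad [v,\sigma(\lambda_{g'})(t-\tau)]\equiv0\bmod(t-\tau)^G.
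\]
Here $u\in V[t]$ is one of the entries of $v$. As $l<G$, its coefficient of $t^l$ is a unit. Let $\nu$ be the monomial valuation on $V[t]$ with $\nu(t)=\nu(\tau)=1$. Then $\nu(u)\leq l$, and the two congruences give
\[
\nu\big([\lambda_g(t),\sigma(\lambda_{g'})(t-\tau)]\big)\geq G-l.
\]
Setting $t=\tau$, we find
\begin{equation}\label{agree}
[\lambda_g(\tau),\sigma(\lambda_{g'}(0))]\equiv0\mod\tau^{G-l}.
\end{equation}

In particular $\lambda_g(0)$ and $\lambda_{g'}(0)$ span the same line, for every choice of the embeddings into $\kappa$ over $\FF$. Take $g'$ to be a conjugate of $g$. The line is then fixed by $\operatorname{Aut}(\kappa/\FF)$, so it is defined over the perfect closure of $\FF$. Repeated doubling $g\mapsto g\#g$ links any two members of $\cT_\epsilon$ by a chain in which consecutive sizes differ by a factor of at most $2$. So the line is the same for all $g\in\cT_\epsilon$. Let $\Phi$ be the differential line which it defines.

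The primitive vectors $\sigma(\lambda_g(0))^{(q)}$ and $\Phi(j^r\gamma)(\tau)$ are proportional. Hence \eqref{agree} with $g'=g$ gives $[\lambda_g^{(q)},\Phi(j^r\gamma)]\equiv0\bmod t^{G-l}$. Since $G-l\geq\delta|g|$, the lemma follows.
\end{proof}

Fix one $\epsilon$ which works for all breaks, with differential lines $\Phi_\rho$. We may take them on a common $J_rX$. Let $Z$ be the union of their zero loci. The next lemma says that attaching a nearly minimal tooth to a fixed one increases $w_\rho$ by at most the degree of $\Phi_\rho$.

\begin{lem}\label{increment}
Let $h$ be a pointed tooth avoiding $Z$. For every $g\in\cT_\epsilon$ with $|g|$ large enough, there is a tooth $g^+$ with $|g^+|=|g|+|h|$ such that $w_i(g^+)\leq w_i(g)+w_i(h)$ for all $i$, and
\[
w_\rho(g^+)\leq w_\rho(g)+\deg_{\Phi_\rho}[h]\qquad\text{for every break }\rho.
\]
\end{lem}

\begin{proof}
Let $h$ be defined over $O$. As $h$ is pointed, the reduction of $g$ equals the expansion of $h$ at $t=0$ over some algebraically closed field $K'\supset O$. Choose a valuation ring $V$ of $K'$ dominating $O$, and attach $g$ at $t=0$ by Lemma \ref{attach}. This gives $g^+$ and the first two assertions.

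Fix a break $\rho$, with $\Phi_\rho:L\to F_q^*\wedge^\rho T$. Let $\mathcal W=\Gamma(\Sigma,h^*F_q^*\wedge^\rho T)$, a free $O[[t]]$-module. Let $\varphi\in\mathcal W$ be the image under $\Phi_\rho(j^rh)$ of a generator of $h^*L$. Its reduction has pole order $L\cdot[h]$. Since $h$ avoids $Z$, the section $\varphi$ has no zero on $\Sigma$. So $\varphi\not\equiv0\bmod t$, and there is a linear form $\xi$ on $\mathcal W$ with $\xi(\varphi)=t^c$. The integer $c$ does not depend on $g$.

Let $t^{-w_\rho(g)}v$ be an element as in \eqref{element}, so that $v^{(q)}\in\mathcal W\otimes_OV$. Put $G=\lfloor\delta|g|\rfloor$, and assume that $G>c$. By Lemma \ref{align}, $[v^{(q)},\varphi]\equiv0\bmod t^G$. Applying $\xi$ gives
\[
t^cv^{(q)}\equiv\xi(v^{(q)})\,\varphi\mod t^G\,\mathcal W\otimes_OV.
\]
As $\varphi\not\equiv0\bmod t$, the series $\xi(v^{(q)})$ is divisible by $t^c$. Thus
\[
v^{(q)}\equiv u\varphi\mod t^{G-c}\,\mathcal W\otimes_OV
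\]
with $u\in V[[t]]$. Now reduce modulo the maximal ideal of $V$. The error term has pole order at most $qw_\rho(h)-G+c$, which is less than $L\cdot[h]$ for large $|g|$. So the reduction of $v$ has pole order at most $(L\cdot[h])/q$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
It suffices to show that $a_n>0$. Take $h_1,\dots,h_l$ from Corollary \ref{supply} for the set $Z$, and fix a small $\theta>0$. Let $g$ run through a sequence of teeth with $|g|\to\infty$ and $a(g)/|g|\to a$. Starting from $g$, apply Lemma \ref{increment} with $h_1,\dots,h_l$ in turn, and repeat this $\lfloor\theta|g|/\sum|h_j|\rfloor$ times. If $\theta$ is small and $|g|$ is large, all the intermediate teeth lie in $\cT_\epsilon$. Passing to a limit, we get $b\in\mathcal A$ with
\[
w_i(b)\leq\frac{w_i(a)+\theta c_i}{1+\theta}.
\]
Here the constants $c_i$ do not depend on $\theta$, and $c_\rho=1-\eta$ at every break. By \eqref{minimal}, $b\to a$ as $\theta\to0$.

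Convexity of $\Psi$ and partial summation give
\[
0\leq\Psi(b)-\Psi(a)\leq m\sum_{i<n}\big(\exp(-mb_{i+1})-\exp(-mb_i)\big)\big(w_i(b)-w_i(a)\big).
\]
The first factor in each term is nonnegative. Insert the bound for $w_i(b)$, divide by $\theta$, and let $\theta\to0$. Only the breaks contribute to the limit. With $\omega_i=\exp(-ma_i)$, we obtain
\[
\sum_{i<n}(\omega_{i+1}-\omega_i)(a_{i+1}+\dots+a_n-\eta)\geq0.
\]
Since $\sum a_i=1$, this says that
\[
\sum_ia_i\omega_i\geq\omega_1+\eta(\omega_n-\omega_1)\geq\eta\,\omega_n.
\]
Each $a_i\omega_i$ is at most $1/m$. So $\omega_n\leq n/(m\eta)<1$, that is, $a_n>0$.
\end{proof}

\section{Stability and differential forms}\label{sec:cor}

We use two theorems of Mehta and Ramanathan. First, if $\mu_{\max}(\Omega_X)\leq0$, then Frobenius pull-backs of semistable sheaves on $X$ are semistable \cite{MR83}. Second, the Harder--Narasimhan filtration of a torsion free sheaf restricts to the Harder--Narasimhan filtration on a general complete intersection curve of suitable large multidegree \cite{MR82}. The descent estimate below is a standard one; compare \cite[Section 2]{Lan}.

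\begin{proof}[Proof of Corollary \ref{stable}]
We may assume that $n\geq2$ and that $H$ is a multiple of the polarization. By the first theorem, $\mu_{\min}(F_q^*T)=q\mu_{\min}(T)$. Choose $q$ so that this exceeds $nc_0H^n$, and put $E=F_q^*T$. By the second theorem, there is a multidegree for which the generic complete intersection curve $C$ satisfies $\mu_{\min}(E|_C)>nb$, where $b=c_0H\cdot C$.

Let $Y$ be the total space of the family of these complete intersections, parametrized by equations on $\PP^N$. It is a fiber product of projective bundles over $X$. The bundle of forms of a given degree vanishing at a point of $\PP^N$ is globally generated after twisting by $\OO(1)$. So $T_Y(c_0H)|_C$ is an extension of globally generated bundles.

Let $E'$ be any bundle of rank $n$ on $C$. Suppose that two consecutive Harder--Narasimhan slopes of $F_p^*E'$ differ by more than $b$. Then the second fundamental form of that step of the filtration, for the canonical connection on $Y$, vanishes. So the step descends to $E'$ by Cartier's theorem. Consider the quotient by the last such step, or all of $F_p^*E'$ if there is none. Its slope is at least $p\mu_{\min}(E')$, and its slope gaps are at most $b$. Hence
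\[
\mu_{\min}(F_p^*E')\geq p\,\mu_{\min}(E')-(n-1)b.
\]
By iteration, the minimal slopes of the Frobenius pull-backs of $E|_C$ tend to infinity. So $E|_C$ is ample, and therefore so is $T|_C$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mumford}]
Clearly (1) implies (2). Under (2), curves on which $T$ is ample cover an open subset of $X$. This gives (3), and hence $H^0(X,\Omega^i_X)=0$ for $i>0$.

Assume (3). By Igusa's theorem \cite{Igu}, one-forms on the Albanese variety inject into $H^0(X,\Omega_X)=0$. So the Albanese variety is trivial, and numerically trivial line bundles are torsion. Suppose that $\Omega_X$ has a subsheaf of rank $i>0$ and nonnegative degree. Its determinant is ample or torsion, and it embeds in $\Omega_X^i\subset\Omega_X^{\otimes i}$. A power of it has a nonzero section, which contradicts (3). So $\mu_{\max}(\Omega_X)<0$. In particular $X$ is Fano, and Corollary \ref{stable} gives (1).

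If $\operatorname{Pic}X$ is generated by an effective ample divisor, then the determinant itself has a nonzero section. So the same argument works assuming only that $H^0(X,\Omega_X^i)=0$ for $i>0$.
\end{proof}

\end{document}
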